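\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{cor}[theorem]{\bf Corollary}
\newtheorem{defi}[theorem]{\bf Definition}
\newtheorem{clm}[theorem]{\bf Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Tripod packings have exponent below two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f(n)$ be the largest number of triples in $[n]^3$ such that, of any two of them,
one exceeds the other in at least two coordinates. Estimating $f(n)$ is Stein's tripod
packing problem. The $(6,3)$-theorem gives $f(n)=o(n^2)$, and Gowers and Long left open
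whether a power of $n$ can be saved. We show that it can: $f(n)\le n^{1.98}$ for every $n$.

The power saving follows by applying the $(6,3)$-theorem to blocks
of triples instead of single triples. A second proof gives the numerical value.
\end{abstract}

\maketitle

\section{Notation, the tripod problem}

Put $[n]=\{1,\dots,n\}$. A {\em triple} is an element $x=(x_1,x_2,x_3)$ of a product of
three linearly ordered sets. Indices of coordinates are read modulo $3$. For a set $S$ of
triples, $V_i(S):=\{x_i: x\in S\}$ is its $i$th projection.

\begin{defi}
A set $S$ of triples is {\em $2$-comparable} if for any two distinct members of $S$, one
is strictly smaller than the other in at least two coordinates.
\end{defi}

Two triples that differ in every coordinate satisfy this automatically. Hence $S$ is
$2$-comparable if and only if, for all distinct $x,y\in S$ and all $i$,
\begin{equation}\label{eq:M}
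x_i=y_i \ \Longrightarrow\
(x_{i+1}<y_{i+1} \text{ and } x_{i+2}<y_{i+2}) \text{ or }
(x_{i+1}>y_{i+1} \text{ and } x_{i+2}>y_{i+2}).
\end{equation}
That is, every axis-parallel plane meets $S$ in a strictly increasing sequence.

Let $f(n_1,n_2,n_3)$ be the maximum size of a $2$-comparable subset of
$[n_1]\times[n_2]\times[n_3]$, and let $f(n):=f(n,n,n)$. Only the order of the coordinates
matters, so the same maximum applies to all sets with $|V_i(S)|\le n_i$. Two coordinates
determine a member of $S$, and therefore
\begin{equation}\label{eq:triv}
f(n_1,n_2,n_3)\le \min\{n_1n_2,\,n_2n_3,\,n_3n_1\}.
\end{equation}

This is a Tur\'an problem: $S$ is a $3$-partite $3$-graph with ordered parts, and
\eqref{eq:M} forbids finitely many ordered pairs of edges. Reading a triple as
(column, row, entry), one gets the {\em monotone matrices} of Stein and Szab\'o~\cite{ss}.
The connection with tripods is recalled in Section~\ref{sec:related}.

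\section{Subquadratic bounds and the exponent}

The problem goes back to Stein's work on packing semicrosses~\cite{stein}. The function $f$
was studied by Hamaker and Stein~\cite{hs}; see also~\cite{ss,op}. It is increasing and
supermultiplicative (Lemma~\ref{le:prod}), so the limit
\[
\tau:=\lim_{n\to\infty}\frac{\log f(n)}{\log n}
\]
exists, and $\tau\le2$ by~\eqref{eq:triv}. Gowers and Long~\cite{gl} constructed examples
showing $\tau\ge1.546$.

Tiskin~\cite{tiskin} proved $f(n)=o(n^2)$ with the regularity method. This also follows
from the $(6,3)$-theorem of Ruzsa and Szemer\'edi~\cite{rsz}, as in Loh's note~\cite{loh}.
With the removal bound of Fox~\cite{fox} it gives
\begin{equation}\label{eq:old}
f(n)\le n^2/\exp(\Omega(\log^* n)),
\end{equation}
the best earlier upper bound that we know of. No improvement of the $(6,3)$-theorem can
give $\tau<2$, since the construction in~\cite{rsz}, based on Behrend's sets, has
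$n^{2-o(1)}$ edges. Other problems governed by removal lemmas behave in the same way.
For example, F\"uredi and Gerbner~\cite{fg} gave, for each $k\ge5$, a single $k$-graph
whose Tur\'an number is both $o(n^{k-1})$ and $n^{k-1-o(1)}$.

Loh~\cite{loh} asked for the longest {\em $2$-increasing} sequence in $[n]^3$, in which
each triple is smaller than every later one in at least two coordinates. Such a sequence is
a $2$-comparable set with an additional transitivity property. Gowers and Long~\cite{gl}
used this property to prove an upper bound $n^{2-\eps}$ for Loh's problem. They left open
whether $2$-comparable sets obey such a bound, i.e., whether $\tau<2$.

\section{A power saving for tripods}

We answer this question in the affirmative.

\begin{theorem}\label{main}
For all positive integers $n_1,n_2,n_3$ we have
\[
f(n_1,n_2,n_3)\le (n_1n_2n_3)^{0.66}.
\]
In particular $f(n)\le n^{1.98}$ for every $n$, and $\tau\le 1.98$.
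\end{theorem}

We give independent proofs of the following two statements.

\smallskip
(\ref{main}.a)\quad There is a $\theta<2/3$ such that
$f(n_1,n_2,n_3)\le(n_1n_2n_3)^\theta$ for all $n_1,n_2,n_3$.

(\ref{main}.b)\quad One can take $\theta=0.66$.
\smallskip

Statement (\ref{main}.a) already settles the question, and its proof borrows one step, sorting
into classes before applying removal, from the upper
bound argument of F\"uredi and Gerbner~\cite{fg}. Their hypergraph need not satisfy the
hypothesis of the removal lemma. So they record, for each edge $e$, the set $D(e)$ of
directions in which $e$ has a neighbour, sort the edges by this type, and apply removal
inside one class. We sort the blocks of an $m\times m\times m$ grid, using a different notion
of type. The blocks that matter fall into a bounded number of classes, and each class is
again $2$-comparable. The $(6,3)$-theorem is thus needed for only one value of $m$, and
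induction repeats its gain at every scale. Contracting blocks in this way is familiar from
the theorem of Marcus and Tardos~\cite{mt}. An induction hypothesis of the form
$(n_1n_2n_3)^\theta$ was used by Gowers and Long~\cite{gl}.

For (\ref{main}.b) we take $m=2$, allow weights, and replace the removal lemma by a direct
computation. The value of $\tau$ remains unknown.

\medskip
\noindent{\em Problem.}\enskip {\em Determine $\tau\in[1.546,\,1.98]$, and decide whether}
$f(n)=\Theta(n^\tau)$.
\medskip

Section~\ref{sec:related} lists some consequences. Sections~\ref{sec:tools}
and~\ref{sec:RS} collect the tools, and (\ref{main}.a) is proved in
Section~\ref{sec:blocks}. Section~\ref{sec:signs} reduces (\ref{main}.b) to a statement
about six random signs, which is proved in Section~\ref{sec:explicit}.

\section{Semicrosses and longer tuples}\label{sec:related}

Let $e_1,\dots,e_d$ be the standard basis of $\Z^d$. The {\em semicross} with arms of
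length $n$ is the set $\{te_i: 0\le t\le n,\ i\in[d]\}$, and the origin is its {\em apex}.
For $d=3$ it is called a {\em tripod}.

\begin{cor}
Let $d\ge3$. A union of pairwise disjoint translates of the semicross with arms of length
$n$ has upper density at most $(d+1)n^{-0.02}$ in $\Z^d$.
\end{cor}

\begin{proof}
Consider the apexes in a translate of $[n]^d$ whose last $d-3$ coordinates are prescribed.
If two of them violate~\eqref{eq:M}, then for some $j\ne l$ they differ only in coordinates
$j$ and $l$, and $x_j\le y_j$, $x_l\ge y_l$. Their semicrosses then share the point
$x+(y_j-x_j)e_j=y+(x_l-y_l)e_l$, which is impossible. Hence each translate of $[n]^d$
contains at most $n^{d-3}f(n)\le n^{d-1.02}$ apexes. A semicross has $dn+1\le(d+1)n$ points.
\end{proof}

Following~\cite{gl}, call a subset of $[n]^r$ {\em $s$-comparable} if, of any two of its
members, one is strictly smaller than the other in at least $s$ coordinates. The pigeonhole
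principle bounds its size by $n^{r-s+1}$, and this is sharp for $s=1$ and $s=r$. In all
other cases a power of $n$ can be saved.

\begin{cor}
If $2\le s<r$, then an $s$-comparable subset of $[n]^r$ has at most $n^{r-s+0.98}$ members.
\end{cor}

\begin{proof}
Deleting $s-2$ coordinates gives a $2$-comparable set of the same size. Prescribing
$r-s-1$ of the remaining coordinates leaves at most $f(n)$ members.
\end{proof}

Theorem~\ref{main} contains the power saving of Gowers and Long for $2$-increasing sequences
as a special case. It also applies to the $256$ Tur\'an problems for triangles on a convex
point set studied by Aronov, Dujmovi\'c, Morin, Ooms and da~Silveira~\cite{admos}.
They solved $248$ of these up to a logarithmic factor and reduced the other eight to tripod
packing.

\section{Lemmas and tools}\label{sec:tools}

Given two sets of triples $S$ and $S'$, identify $(x,x')\in S\times S'$ with the triple
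whose $i$th coordinate is $(x_i,x_i')$, and order these pairs lexicographically.
The following product construction is well known.

\begin{lemma}\label{le:prod}
If $S$ and $S'$ are $2$-comparable, then so is $S\times S'$. Consequently
\[
f(n_1,n_2,n_3)\,f(n_1',n_2',n_3')\le f(n_1n_1',n_2n_2',n_3n_3').
\]
\end{lemma}

\begin{proof}
Let $(x,x')\ne(y,y')$. If $x\ne y$, then the two coordinates in which one of $x,y$ is
smaller than the other work for the product too. If $x=y$, use $x'$ and $y'$.
\end{proof}

The {\em height} of an element $q$ of a finite partially ordered set is the largest size of
a chain with top element $q$. Distinct elements of equal height are incomparable.

The only external result in our proofs is the $(6,3)$-theorem. A {\em linear triangle}
consists of three edges whose pairwise intersections are three distinct single vertices.

\begin{theorem}[Ruzsa and Szemer\'edi~\cite{rsz}]\label{th:rs}
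Suppose that a $3$-graph on $n$ vertices has no two edges sharing two vertices, and has no
linear triangle. Then it has $o(n^2)$ edges.
\end{theorem}

\section{Tiskin's $f(n)=o(n^2)$ from the $(6,3)$-theorem}\label{sec:RS}

The next statement is known~\cite{tiskin,loh}. Section~\ref{sec:blocks} depends on it, so we
recall its short proof.

\begin{cor}\label{co:o}
We have $f(m)=o(m^2)$ as $m\to\infty$.
\end{cor}

\begin{proof}
View a $2$-comparable set $S\subseteq[m]^3$ as a $3$-partite $3$-graph on $3m$ vertices.
By~\eqref{eq:M}, no two edges share two vertices. Suppose that there is a linear triangle.
Any two of its three intersection vertices lie in a common edge, so the three lie in
different parts. Thus its edges are
\[
(c_1,b_2,b_3),\quad (b_1,c_2,b_3),\quad (b_1,b_2,c_3),\qquad\text{where } c_i\ne b_i.
\]
Applying~\eqref{eq:M} to the $i$th and $j$th edge gives $(c_i-b_i)(c_j-b_j)<0$. Three real
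numbers cannot have pairwise opposite signs. So Theorem~\ref{th:rs} applies.
\end{proof}

\section{Proof of Theorem~\ref{main}, an exponent below two}\label{sec:blocks}

Here we prove (\ref{main}.a). Set $\delta:=24^{-4}$ and $L:=(72/\delta)^3$. By
Corollary~\ref{co:o} we can fix an integer $m\ge3$, and after that a number
$\theta\in[3/5,2/3)$, such that
\begin{equation}\label{eq:const}
f(m)\le \frac{\delta^3m^2}{72L}\qquad\text{and}\qquad m^{2-3\theta}\le2.
\end{equation}
We show by induction on $N:=|V_1(S)|\,|V_2(S)|\,|V_3(S)|$ that every finite $2$-comparable
set $S$ satisfies
\begin{equation}\label{eq:ind}
|S|\le mN^\theta .
\end{equation}
This is enough. Indeed, applying~\eqref{eq:ind} to the $t$th power of $S$
(Lemma~\ref{le:prod}) gives $|S|\le m^{1/t}N^\theta$, and we may let $t\to\infty$.

We may assume that $V_i(S)=[n_i]$. If $n_i<m$ for some $i$, then~\eqref{eq:triv} gives
$|S|\le n_i\sqrt{n_{i+1}n_{i+2}}=\sqrt{n_iN}\le mN^\theta$. So suppose that $n_i\ge m$ for
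all $i$.

Cut $[n_i]$ into $m$ consecutive intervals, each of size at most $b_i:=2n_i/m$. Note that
$b_i<n_i$. The products of these intervals are the {\em blocks}, indexed in the natural way
by $q\in[m]^3$. Let $S_q$ be the part of $S$ in block $q$, and put
\[
\alpha_i(q):=\frac{|V_i(S_q)|}{b_i}\in[0,1],\qquad K:=m(b_1b_2b_3)^\theta .
\]
The induction hypothesis yields
\begin{equation}\label{eq:block}
|S_q|\le K\bigl(\alpha_1(q)\alpha_2(q)\alpha_3(q)\bigr)^\theta\le K.
\end{equation}
The members of $S$ with a given $i$th coordinate form an increasing sequence, so they meet
at most $2m-1$ blocks. Therefore
\begin{equation}\label{eq:alpha}
\sum_q\alpha_i(q)\le \frac{n_i(2m-1)}{b_i}\le m^2\qquad(i=1,2,3).
\end{equation}

Call $q$ {\em heavy} if $\alpha_i(q)>\delta$ for all three $i$, and {\em light} otherwise.
As $\theta-1/3>1/4$, the inequality of arithmetic and geometric means shows that for a
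light $q$
\[
\bigl(\alpha_1(q)\alpha_2(q)\alpha_3(q)\bigr)^\theta\le
\delta^{1/4}\,\frac{\alpha_1(q)+\alpha_2(q)+\alpha_3(q)}{3}.
\]
By~\eqref{eq:block} and~\eqref{eq:alpha} we get
\begin{equation}\label{eq:light}
\sum_{q\text{ light}}|S_q|\le \delta^{1/4}Km^2=\frac{Km^2}{24}.
\end{equation}

Let $T$ be the set of heavy blocks. By~\eqref{eq:alpha}, $|T|\le m^2/\delta$. A {\em line in
direction $i$} is a set of $m$ elements of $[m]^3$ that differ only in coordinate $i$.
For $q\in T$, let $D(q)$ be the set of those $i$ for which the line through $q$ in direction
$i$ contains more than $L$ heavy blocks.

Take a line in direction $i$ with exactly $h>L$ heavy blocks. The union of the corresponding
sets $S_q$ has projections of size at most $\min\{hb_i,n_i\}$, $b_{i+1}$ and $b_{i+2}$.
By induction it has at most $Kh^\theta\le KhL^{-1/3}$ members. Parallel lines are disjoint,
so summing over all such lines in the three directions gives
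\begin{equation}\label{eq:lines}
\sum_{q\in T,\ D(q)\ne\emptyset}|S_q|\le 3KL^{-1/3}|T|\le\frac{Km^2}{24}.
\end{equation}

It remains to deal with $T_0:=\{q\in T: D(q)=\emptyset\}$.

\begin{clm}
$T_0$ is a union of at most $3L\delta^{-3}$ sets, each of which is $2$-comparable.
\end{clm}

\begin{proof}[Proof of Claim]
Each $q\in T_0$ shares a line with at most $3(L-1)$ other members of $T_0$. So we can colour
$T_0$ greedily with $3L$ colours in such a way that no line contains two blocks of the same
colour.

For each $i$, define a partial order on $T_0$ by
\[
q\prec_i q'\quad\text{if}\quad q_i=q_i',\quad q_{i+1}<q_{i+1}',\quad q_{i+2}>q_{i+2}'.
\]
If $q\prec_iq'$, then $V_i(S_q)$ and $V_i(S_{q'})$ are disjoint by~\eqref{eq:M}. Along a
chain of $\prec_i$, these disjoint sets have more than $\delta b_i$ elements each, and they
all lie in one interval of size at most $b_i$. Hence every height in $\prec_i$ is less than
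$1/\delta$.

Let the {\em type} of $q$ consist of its colour and its three heights. There are at most
$3L\delta^{-3}$ types. Suppose that $q\ne q'$ have the same type and $q_i=q_i'$. They have
the same colour, so they differ in both of the other coordinates. They have the same height
in $\prec_i$, so these two differences have the same sign. Thus each type class
satisfies~\eqref{eq:M}.
\end{proof}

By the Claim and~\eqref{eq:const}, $|T_0|\le3L\delta^{-3}f(m)\le m^2/24$. Combining this with
\eqref{eq:block}, \eqref{eq:light} and~\eqref{eq:lines}, we obtain
\[
|S|\le\frac{Km^2}{8}=\frac{8^\theta m^{2-3\theta}}{8}\,mN^\theta\le mN^\theta .
\]
This proves~\eqref{eq:ind}, and with it (\ref{main}.a). \qed

\section{Proof of Theorem~\ref{main}, reduction to six signs}\label{sec:signs}

We turn to (\ref{main}.b). We cut each coordinate at its median with respect to an extremal
weighting. Below, $a_i$ records the side of the $i$th median. The sign $t_i$ is the type of
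the $i$th coordinate: it records on which side its increasing sequence passes the other two
medians.

\begin{lemma}\label{le:signs}
Let $1<p\le2$, and suppose that $f(n_1,n_2,n_3)>(n_1n_2n_3)^{1/p}$ for some $n_1,n_2,n_3$.
Then there are random variables $a_1,a_2,a_3,t_1,t_2,t_3$ with values in $\{-1,1\}$ such
that
\begin{align}
&\E a_i=0 \qquad(i=1,2,3),\label{eq:i}\\
&t_i(a_{i+1}-a_{i+2})=|a_{i+1}-a_{i+2}|\qquad(i=1,2,3),\label{eq:ii}\\
&\E[u_1u_2u_3]\le\prod_{i=1}^3(\E u_i^p)^{1/p}\label{eq:iii}
\end{align}
whenever each $u_i$ is a nonnegative function of the pair $(a_i,t_i)$.
\end{lemma}

\begin{proof}
Let $S\subseteq[n_1]\times[n_2]\times[n_3]$ be $2$-comparable with
$|S|>(n_1n_2n_3)^{1/p}$. Choose functions $g_i\colon[n_i]\to[0,\infty)$ with
$\sum_vg_i(v)^p=1$ that maximize
\[
\Lambda:=\sum_{x\in S}g_1(x_1)g_2(x_2)g_3(x_3).
\]
Constant functions show that $\Lambda>1$. Let $X$ be the random member of $S$ that equals
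$x$ with probability $g_1(x_1)g_2(x_2)g_3(x_3)/\Lambda$.

Put $G(v):=\sum_{x\in S,\,x_1=v}g_2(x_2)g_3(x_3)$. The function $g_1$ maximizes
$\sum_v g_1(v)G(v)$, so the equality case of H\"older's inequality gives
$G=\Lambda g_1^{p-1}$. Hence $\Pr(X_1=v)=g_1(v)^p$, and likewise for $X_2$ and $X_3$.
Now let $u_i\ge0$ be any functions on $[n_i]$. Comparing the products $g_iu_i$ with the
maximizers, we get
\begin{equation}\label{eq:H}
\E\prod_{i=1}^3u_i(X_i)=\frac1\Lambda\sum_{x\in S}\prod_{i=1}^3g_i(x_i)u_i(x_i)
\le\prod_{i=1}^3\bigl(\E\,u_i(X_i)^p\bigr)^{1/p}.
\end{equation}

No $X_i$ is constant. For if, say, $X_1=v$ with probability one, then $\Lambda=G(v)$.
The triples with $x_1=v$ have distinct second coordinates and distinct third coordinates.
The Cauchy--Schwarz inequality and $p\le2$ would then give
$\Lambda\le\|g_2\|_2\|g_3\|_2\le1$. So there is a $\rho<1$ with $\Pr(X_i=v)\le\rho$ for all
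$i$ and $v$.

Take $M$ independent copies of $X$, and regard them as one random member $Y$ of the power
$S^M$. This power is $2$-comparable by Lemma~\ref{le:prod}. Inequality~\eqref{eq:H} holds
for $Y$ as well, by induction on $M$. Indeed, apply~\eqref{eq:H} to the last copy with the
others fixed, and then apply the induction hypothesis to the three resulting conditional
$p$-norms.

Each value of $Y_i$ has probability at most $\rho^M$. So there is a nondecreasing function
$a_i$ of $Y_i$, with values in $\{-1,1\}$, such that $|\E a_i|\le\rho^M$. By~\eqref{eq:M},
among the members of $S^M$ with a given $i$th coordinate $v$, the pair $(a_{i+1},a_{i+2})$
cannot take both of the values $(1,-1)$ and $(-1,1)$. Set $t_i(v):=1$ if it takes the first
value, and $t_i(v):=-1$ otherwise. Then~\eqref{eq:ii} holds. So does~\eqref{eq:iii},
because $a_i$ and $t_i$ are functions of $Y_i$.

Finally, let $M\to\infty$ along a subsequence on which the joint distribution of the six
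signs converges. The limit satisfies~\eqref{eq:i}, \eqref{eq:ii} and~\eqref{eq:iii}.
\end{proof}

\section{Proof of Theorem~\ref{main}, the exponent $1.98$}\label{sec:explicit}

Let $\theta:=0.66$, $p:=1/\theta=50/33$ and $\ell:=p-1=17/33$. By Lemma~\ref{le:signs},
it suffices to derive a contradiction from~\eqref{eq:i}, \eqref{eq:ii} and~\eqref{eq:iii}.
We do this by estimating
\[
w:=\Pr(t_1=t_2=t_3)
\]
from both sides. Write
\[
\beta_i:=\E t_i,\qquad \sigma_i:=\E[a_it_i],\qquad
R:=\sum_{i<j}\E[a_ia_j],\qquad \nu:=\sum_{i\ne j}\E[a_it_j],
\]
and put $\beta:=(\beta_1+\beta_2+\beta_3)/3$ and $\sigma:=(\sigma_1+\sigma_2+\sigma_3)/3$.

\begin{clm}\label{cl:up}
$4w\le1.04\,(1+\beta^2+\sigma^2)$.
\end{clm}

\begin{proof}[Proof of Claim]
If $t_1=t_2=t_3$, then the left sides of~\eqref{eq:ii} add up to zero, so $a_1=a_2=a_3$.
For $a,t\in\{-1,1\}$ we have $\Pr(a_i=a,\,t_i=t)=(1+t\beta_i+at\sigma_i)/4$,
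by~\eqref{eq:i}. Apply~\eqref{eq:iii} to the indicators of these three events, and then
use the inequality of arithmetic and geometric means. This gives
\[
w\le\sum_{a,t}\ \prod_{i=1}^3\Bigl(\frac{1+t\beta_i+at\sigma_i}{4}\Bigr)^{\theta}
\le64^{-\theta}\sum_{a,t}(1+t\beta+at\sigma)^{3\theta}.
\]
The squares of the four numbers $1+t\beta+at\sigma$ have average $1+\beta^2+\sigma^2$.
Since $3\theta\le2$, the last sum is at most
$4(1+\beta^2+\sigma^2)^{3\theta/2}\le4(1+\beta^2+\sigma^2)$. Finally,
$16\cdot64^{-\theta}=2^{0.04}\le1.04$.
\end{proof}

For the other direction we linearize~\eqref{eq:iii}. This is the usual passage from
hypercontractivity to correlation, as in Ahlswede and G\'acs~\cite{ag}. Let $u_i$ be any
real function of $(a_i,t_i)$, and apply~\eqref{eq:iii} to $1+\eps(u_i-\E u_i)$ with small
$\eps>0$. The left side is $1+\eps^2\sum_{i<j}\Cov(u_i,u_j)+O(\eps^3)$, and the right side
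is $1+\frac{\ell}{2}\eps^2\sum_i\Var u_i+O(\eps^3)$. Hence
\begin{equation}\label{eq:Q}
2\sum_{i<j}\Cov(u_i,u_j)\le\ell\sum_i\Var u_i .
\end{equation}
Adding over coordinates, we see that~\eqref{eq:Q} also holds for functions with values in
$\mathbb R^2$, where variance and covariance are defined by the inner product.

\begin{clm}\label{cl:low}
$4w\ge\frac{93}{88}+\frac32(\beta^2+\sigma^2)$.
\end{clm}

\begin{proof}[Proof of Claim]
We use~\eqref{eq:Q} three times. First, the choice $u_i=a_i$ gives
\begin{equation}\label{eq:t0}
R\le\tfrac32\ell .
\end{equation}

Second, take $u_i=a_i-\kappa t_i$ with $\kappa$ real. We have
\[
\ell\sum_i\Var t_i-2\sum_{i<j}\Cov(t_i,t_j)
=(1+\ell)\sum_i\Var t_i-\Var(t_1+t_2+t_3)\le3(1+\ell),
\]
so~\eqref{eq:Q} implies
\begin{equation}\label{eq:t1}
2R-2\kappa\nu\le3\ell-6\ell\kappa\sigma+3(1+\ell)\kappa^2 .
\end{equation}

Third, let $y_1,y_2,y_3\in\mathbb R^2$ be unit vectors with sum zero, and put
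$z_i:=(y_{i-1}-y_{i+1})/2$. For $i\ne j$,
\[
y_i\cdot y_j=-\tfrac12,\quad z_i\cdot z_i=\tfrac34,\quad z_i\cdot z_j=-\tfrac38,\quad
y_i\cdot z_i=0,\quad y_i\cdot z_{i+1}=\tfrac34,\quad y_i\cdot z_{i+2}=-\tfrac34 .
\]
For real $\lambda$, let $c_i:=t_i-\lambda a_i$ and $u_i:=c_iy_i+a_iz_i$. Then
\begin{align*}
\sum_i\Var u_i&=\tfrac{21}{4}-\sum_i\beta_i^2-6\lambda\sigma+3\lambda^2,\\
2\sum_{i<j}\Cov(u_i,u_j)&=-\sum_{i<j}\Cov(c_i,c_j)-\tfrac34R
+\tfrac32\sum_i\E[c_i(a_{i+1}-a_{i+2})].
\end{align*}
The sum $\sum_{i<j}t_it_j$ equals $3$ when the $t_i$ agree, and $-1$ otherwise. Thus
\[
\sum_{i<j}\Cov(c_i,c_j)=4w-1-\sum_{i<j}\beta_i\beta_j-\lambda\nu+\lambda^2R.
\]
Moreover $\sum_ia_i(a_{i+1}-a_{i+2})=0$ and $|a_{i+1}-a_{i+2}|=1-a_{i+1}a_{i+2}$,
so~\eqref{eq:ii} gives
\[
\sum_i\E[c_i(a_{i+1}-a_{i+2})]=3-R .
\]
Substituting these into~\eqref{eq:Q}, we get
\[
\tfrac{11}{2}-4w+\sum_{i<j}\beta_i\beta_j+\ell\sum_i\beta_i^2+\lambda\nu-\tfrac94R
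\le\tfrac{21}{4}\ell-6\ell\lambda\sigma+(3\ell+R)\lambda^2 .
\]
Since $\ell\ge1/2$, the two sums on the left add up to at least
$\frac12(\beta_1+\beta_2+\beta_3)^2=\frac92\beta^2$. Using~\eqref{eq:t0} on the right, we
arrive at
\begin{equation}\label{eq:t2}
\tfrac{11}{2}-4w+\tfrac92\beta^2+\lambda\nu-\tfrac94R
\le\tfrac{21}{4}\ell-6\ell\lambda\sigma+\tfrac92\ell\lambda^2 .
\end{equation}

Now take $\kappa=4\lambda/9$ in~\eqref{eq:t1}, multiply by $9/8$, and add the result
to~\eqref{eq:t2}. Both $R$ and $\nu$ cancel, and we are left with
\[
\tfrac{11}{2}-4w+\tfrac92\beta^2\le
\tfrac{69}{8}\ell-9\ell\lambda\sigma+\bigl(\tfrac{31}{6}\ell+\tfrac23\bigr)\lambda^2 .
\]
With $\lambda=2\sigma/3$ this becomes
\[
4w\ge\frac{11}{2}-\frac{69}{8}\ell+\frac92\beta^2+\frac{100\ell-8}{27}\sigma^2 .
\]
For $\ell=17/33$ we have $\frac{11}{2}-\frac{69}{8}\ell=\frac{93}{88}$ and
$\frac{100\ell-8}{27}>\frac32$.
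\end{proof}

As $\frac{93}{88}>1.05$ and $\frac32>1.04$, Claims~\ref{cl:up} and~\ref{cl:low} contradict
each other. This proves (\ref{main}.b), and Theorem~\ref{main} follows. \qed

\end{document}
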